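\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem*{Prob}{Problem}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\J{\mathfrak J}
\def\fR{\mathfrak R}
\def\fo{\mathfrak o}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\Ranexp{\R_{\mathrm{an},\exp}}
\def\wt{\widetilde}

\begin{document}

\title[Integrals of power-subanalytic families]
{On volumes and parametric integrals of power-subanalytic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
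Parametric integrals of functions built from subanalytic functions and
real powers are shown to be definable in one o-minimal structure, with no
arithmetic condition on the exponents.
\end{abstract}

\maketitle

\section{Integrals depending on parameters in tame geometry}

\subsection{The problem of van den Dries}
An expansion of the real field is \emph{o-minimal} if its definable subsets
of $\R$ are finite unions of points and intervals. In such a structure the
number of connected components is bounded in every definable family of
sets. Definable functions can be composed, inverted and differentiated, but
the \emph{parametric integral}
\begin{equation}\label{eq:I}
 I_f(x)=\int_{\R^n}f(x,y)\,dy,\qquad x\in\R^m,
\end{equation}
of a definable function is usually not definable. In 1997 van den Dries
singled out the following question as an important open problem \cite{vdD}.

\begin{Prob}
Given an o-minimal structure, are the parametric integrals of its definable
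functions definable in a larger o-minimal structure?
\end{Prob}

Antiderivatives of functions of one variable are covered by the Pfaffian
closure \cite{Sp}. The difficulty lies in the parameters.

\subsection{Analytic nature of the integrals: rational versus real exponents}

\subsubsection{Subanalytic integrands}
Let $f$ be globally subanalytic, that is, definable in $\R_{\mathrm{an}}$.
Comte, Lion and Rolin proved that $I_f$ is a polynomial in subanalytic
functions and their logarithms \cite{LR2,CLR}. Cluckers and Miller showed
that the algebra of such polynomials is stable under integration \cite{CM}.
Thus $I_f$ is definable in $\Ranexp$.

\subsubsection{Power-subanalytic integrands}
Adding all the functions $x^\lambda$, $x>0$, $\lambda\in\R$, gives the
structure $\R_{\mathrm{an}}^{\R}$. Its definable sets and functions are
called \emph{power-subanalytic}. Here integration creates small
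denominators. If $g=\sum a_{pq}z_1^pz_2^q$ converges near the closed unit
bidisc and $\lambda>0$, then
\begin{equation}\label{eq:ex}
 \int_t^1g\bigl(z,(t/z)^\lambda\bigr)\frac{dz}z
 =\sum_{p,q}a_{pq}\frac{t^{q\lambda}-t^p}{p-q\lambda},
\end{equation}
where the fraction means $-t^p\log t$ if $p=q\lambda$. This series
converges, but for Liouville numbers $\lambda$ its re-expansion in powers
of $t$ may diverge. Soufflet showed that, because of such divergence, $I_f$
need not be definable in $\Ranexp$ \cite{So1}.

The known positive results on the Problem avoid this phenomenon. Soufflet
proved non-oscillation for almost all exponents \cite{So2}. Kaiser proved
that $I_f$ is definable in $\Ranexp$ when the exponents are algebraic
numbers \cite{Ka}. Cluckers, Comte, Rolin and Servi allow all exponents, but
only for sums of products of powers and logarithms of subanalytic functions
\cite{CCRS}. As they point out, this excludes Soufflet's example.

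Arbitrary small denominators were overcome by Novikov \cite{No} and by
Bobie\'nski and Marde\v si\'c \cite{BM}, in their local bounds for the zeros
of pseudoabelian integrals. These results concern one equation in one
unknown, and integrals along curves. In another direction, Kaiser, Rolin and
Speissegger \cite{KRS} obtained o-minimality for a class of functions with
divergent expansions; see also \cite{RS}. Their expansions must be free of
logarithms, and in our problem logarithms cannot be split off. Indeed, a
second integration may insert the factor $\log z$ in \eqref{eq:ex}. The
coefficient of $\log t$ then involves the series
$\sum a_{pq}t^p/(p-q\lambda)$, which may diverge, while a germ from
\cite{KRS} with integer exponents has a convergent expansion.

\subsection{Principal result}
We solve the Problem for $\R_{\mathrm{an}}^{\R}$, for all exponents and any
numbers of variables and parameters.

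\begin{Thm}[o-minimality of power-subanalytic integrals]\label{thm:main}
There is an o-minimal expansion $\R_\J$ of $\Ranexp$ with the following
property. For every power-subanalytic $f\colon\R^m\times\R^n\to\R$, the set
of all $x$ for which $f(x,\cdot)$ is integrable, and the function $I_f$ on
this set, are definable in $\R_\J$.
\end{Thm}

\begin{Cor}\label{cor:vol}
For a power-subanalytic set $Y\subset\R^m\times\R^n$ and $k\in\N$, the
$k$-dimensional Hausdorff measure of the fibre $Y_x$ is a function of $x$
definable in $\R_\J$.
\end{Cor}

Consequently, any system of equations and inequalities made from such
integrals and volumes by algebraic operations, $\exp$ and composition has a
solution set with finitely many components, uniformly in the parameters.

The structure $\R_\J$ is generated by algebras $\J_m$ of analytic functions
on $[0,\infty)^m$, defined in Section~\ref{sec:J}. Let $\cC_m$ be the
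algebra of finite sums
\begin{equation}\label{eq:C}
 \sum_i h_i(x)\,Q_i\bigl(-\log\phi_1(x),\dots,-\log\phi_l(x)\bigr),
 \qquad Q_i\in\J_l,
\end{equation}
where $h_i\colon\R^m\to\R$ and $\phi_j\colon\R^m\to(0,1]$ are
power-subanalytic. It contains the power-subanalytic functions and the
logarithms of the positive ones. Theorem~\ref{thm:main} rests on two
results. The first extends the theorem of Cluckers and Miller to real
exponents.

\begin{Thm}\label{thm:stable}
For every $f\in\cC_{m+n}$ there is $F\in\cC_m$ such that $F(x)=I_f(x)$
whenever $f(x,\cdot)$ is integrable.
\end{Thm}

\begin{Thm}\label{thm:finite}
A system $F_1=\dots=F_n=0$ with $F_i\in\J_n$ has finitely many nondegenerate
solutions in $[0,\infty)^n$.
\end{Thm}

The exponents are arbitrary but fixed. We do not treat general integrands
definable in $\Ranexp$, and we do not claim that $\R_\J$ itself is closed
under integration.

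\subsection{Proofs: Mellin multipliers and reduction to arcs}
The starting idea is Novikov's \cite{No}. He leaves the fractions in
\eqref{eq:ex} unsplit, so that their sum stays under control on the
universal cover of the punctured disc. He then acts on the sum by rotations
$t\mapsto e^{i\kappa}t$, which are multipliers for the Mellin transform. His
Petrov operator, with multiplier $\sin\kappa s$, erases a progression of
exponents without dividing by a small denominator. We superpose rotations to
obtain multipliers isolating a single exponent. They yield expansions for a
class in several variables which is closed under convolution
(Section~\ref{sec:J}). Theorem~\ref{thm:stable} then follows by preparation
and integration in one variable at a time, as in \cite{LR2,CM}
(Section~\ref{sec:int}).

To prove Theorem~\ref{thm:finite} we regard an infinite sequence of
solutions as one nonstandard solution, and put it into a connected analytic
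family of solutions. The family is built one exponential scale at a time.
Weierstrass division over non-archimedean fields is used in the manner of
\cite{DD,CL} (Section~\ref{sec:W}). To divide, we must know that a function
with zero expansion vanishes. This is checked on arcs by Ilyashenko's
Phragm\'en--Lindel\"of argument \cite{Il}, in Hardy fields related to those
of \cite{KS,GKS} (Section~\ref{sec:H}). Lion's theorem \cite{Li} converts
Theorem~\ref{thm:finite} into o-minimality.

The preprint \cite{OAI} on Hilbert's sixteenth problem also orders the
scales of an escaping sequence of solutions and contradicts their isolation
by constructing a chart. It gives an abstract criterion for finiteness of
isolated zeros. We have not checked whether $\J$ meets its hypotheses, and
no result of \cite{OAI} is used here.

\section{The class $\J$ and its Mellin multipliers}\label{sec:J}

\subsection{Definition and closure properties}
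We work in the logarithmic variables $w=-\log t$. Call
$\Lambda\subset[0,\infty)$ \emph{discrete} if its bounded subsets are
finite. Finite unions, sums and positive multiples of discrete sets are
discrete, and so is the semigroup generated by a discrete set. An
\emph{exponential polynomial with spectrum in} $\Lambda$ is a finite sum
$\sum P_\alpha(w)e^{-\alpha\cdot w}$ with $\alpha\in\Lambda^m$ and
$P_\alpha\in\R[w]$. Put
$$
 T_\e=\{w\in\C^m:\Re w_i>-\e\text{ for all }i\},\qquad
 \|Q\|_{\e,N}=\sup_{T_\e}\frac{|Q(w)|}{(1+|w|)^N}.
$$

\begin{Def}
A function $Q$ belongs to $\J_m$, with \emph{margin} $\e>0$, if it is the
pointwise limit on $T_\e$ of exponential polynomials $Q^\nu$ which have
spectra in one discrete set and satisfy $\sup_\nu\|Q^\nu\|_{\e,N}<\infty$
for some $N\in\N$.
\end{Def}

By Montel's theorem the convergence is locally uniform, so $Q$ is
holomorphic on $T_\e$. This is a multivariate version of the class with the
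same name in \cite{No}. Clearly $\J_m$ is an $\R$-algebra containing
$\R[w]$. By Cauchy's estimates it contains the derivatives of $Q$, with any
smaller margin.

\begin{Lem}\label{lem:closure}
Let $Q\in\J$ have margin $\e$. The following functions belong to $\J$:
\begin{enumerate}
\item[(a)] $Q(Gw+b)$, where the matrix $G$ and the vector $b$ have
nonnegative entries;
\item[(b)] $h_0(e^{-z})\,Q(w+h(e^{-z}))$, as a function of $(w,z)$, where
$h_0$ and $h=(h_1,\dots,h_m)$ are real and holomorphic near the closed unit
polydisc, and $|h_i|<\e/2$ there for $i\ge1$;
\item[(c)] $\int_0^LQ(w,u,L-u)\,du$, as a function of $(w,L)$;
\item[(d)] $\int_0^\infty e^{-\beta u}Q(w,u)\,du$, where $\beta>0$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), (c) and (d) apply the operation to the approximants $Q^\nu$. The
results are exponential polynomials with spectra in one discrete set. In
particular, the convolution of $u^ie^{-\alpha u}$ and $u^je^{-\alpha'u}$
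involves only the exponents $\alpha$ and $\alpha'$. Polynomial bounds on a
tube persist; in (c) one integrates along the straight segment from $0$ to
$L$. Dominated convergence gives the limits.

For (b) use the approximants
$$
 h_0^\nu(e^{-z})\sum_{|\mu|\le\nu}
 \frac{\partial^\mu Q^\nu(w)}{\mu!}\bigl(h^\nu(e^{-z})\bigr)^\mu,
$$
where $h_0^\nu,h^\nu$ are Taylor polynomials. For $w\in T_{\e/4}$, Cauchy's
estimates with radius $3\e/4$ bound the terms by
$C(1+|w|)^N(2/3)^{|\mu|}$, for large $\nu$ and $z$ in a fixed tube.
\end{proof}

\subsection{Superpositions of Petrov operators}
Let $K\in C_0^\infty(\R)$. Write $K(s)=\int k(\kappa)e^{-i\kappa s}d\kappa$
with a Schwartz function $k$, and put
$$
 \cP_KQ(w,u)=\int_\R k(\kappa)\,Q(w,u+i\kappa)\,d\kappa .
$$
This operator is bounded in each norm $\|\cdot\|_{\e,N}$, and it preserves
pointwise convergence of bounded sequences. We have
$\cP_Ke^{-su}=K(s)e^{-su}$. Differentiation in $s$ shows that if $K$ is
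constant near $\alpha$, then $\cP_K$ multiplies each $u^je^{-\alpha u}$ by
that constant.

\begin{Lem}\label{lem:exp}
Let $Q(w,u)\in\J_{m+1}$ have margin $\e$. There are a discrete set $\Lambda$
and polynomials $Q_\alpha\in\J_m[u]$, $\alpha\in\Lambda$, such that for
every $A\ge0$
\begin{equation}\label{eq:exp}
 Q(w,u)=\sum_{\alpha<A}e^{-\alpha u}Q_\alpha(w,u)+e^{-Au}R_A(w,u),
 \qquad R_A\in\J_{m+1}.
\end{equation}
All $R_A$ and all coefficients of the $Q_\alpha$ have margin $\e$.
\end{Lem}

\begin{proof}
Write $Q^\nu=\sum_\alpha e^{-\alpha u}Q^\nu_\alpha$, with $Q^\nu_\alpha$
polynomial in $u$. Take $K=1$ near $\alpha$ and $K=0$ near the other points
of the common spectrum $\Lambda$. Then
$e^{-\alpha u}Q^\nu_\alpha=\cP_KQ^\nu$. This sequence is bounded in
$\|\cdot\|_{\e,N}$ and converges pointwise. The bound for imaginary $u$
gives $\deg_uQ^\nu_\alpha\le N$. Interpolation at $u=0,\dots,N$ then shows
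that the coefficients converge to elements of $\J_m$ with margin $\e$.

The function
$R^\nu_A=e^{Au}\bigl(Q^\nu-\sum_{\alpha<A}e^{-\alpha u}Q^\nu_\alpha\bigr)$
is an exponential polynomial with nonnegative exponents from a fixed
discrete set. For $-\e<\Re u\le0$ it is bounded by $C(1+|w|+|u|)^N$, with
$C$ independent of $\nu$. For fixed $\nu$ and $w$ it grows at most
polynomially in $\Re u\ge0$. The Phragm\'en--Lindel\"of principle, applied
to $R_A^\nu/(1+|w|+u)^N$, extends the bound to this half-plane, with
$2^{N/2}C$ in place of $C$. Now let $\nu\to\infty$.
\end{proof}

\section{Representation of parametric integrals}\label{sec:int}

\subsection{Preparation}
In this section ``definable'' means power-subanalytic. We use the
preparation theorem of Lion and Rolin \cite{LR1}; see also \cite{Mi}.

\begin{quote}\itshape
Given finitely many definable functions $f_i$ on $\R^m\times\R$, there is a
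finite partition into definable cells such that each cell $C$ either is a
graph over a subset of $\R^m$, or carries representations
$$
 f_i=a_i(x)z^{r_i}U_i(\psi),\quad z=|y-\theta(x)|>0,\quad
 \psi_j=b_j(x)z^{p_j}.
$$
Here $\theta,a_i,b_j$ are definable, $r_i,p_j\in\R$, the finite tuple $\psi$
is bounded on $C$, and the $U_i$ are positive and analytic near the closure
of $\psi(C)$.
\end{quote}

We need a standard refinement.

\begin{Lem}\label{lem:units}
Given $\eta>0$, one may also require that $|\psi_j|\le1$ and that each $U_i$
be holomorphic, with $|U_i-1|<\eta$, near the closed unit polydisc.
\end{Lem}

\begin{proof}
Let $Z$ be the closure of $\psi(C)$, and use the maximum norm. Choose
$\delta>0$ so that $U_i/U_i(c)$ is holomorphic and $\eta$-close to $1$ on
the polydisc of radius $2\delta$ around any real $c$ within distance
$\delta$ of $Z$.

Consider the part of $C$ where $|\psi_j|\le\delta$ whenever $p_j\ne0$. The
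other components of $\psi$ depend only on $x$. Cutting according to their
values, we get finitely many pieces on which $|\psi-c|\le\delta$, with $c$
constant and $c_j=0$ if $p_j\neq0$. Replace $\psi$ by $(\psi-c)/\delta$ and
move $U_i(c)$ into $a_i$.

On the part where $|\psi_j|>\delta$ for some $j$ with $p_j\ne0$, the ratio
of $z$ and $|b_j|^{-1/p_j}$ lies between positive constants. For any
$\delta'>0$ this part splits into finitely many graphs and pieces on which
$z=\beta(x)(1+z')$, with $\beta$ definable and $0<z'<\delta'$. Take
$\theta\pm\beta$ as the new centre, so that $z'$ is a monomial. The new
units are
$$
 (1+z')^{r_i}U_i\bigl((c_j(1+z')^{p_j})_j\bigr),\qquad
 c_j=b_j(x)\beta(x)^{p_j}.
$$
As functions of $(c,z')$ they are analytic near $Z\times\{0\}$ and do not
depend on $\delta'$. So for small $\delta'$ the previous paragraph applies.
Finally decompose all pieces into cells.
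\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}
By Fubini's theorem we may assume $n=1$. Write $f$ as in \eqref{eq:C}, and
let $\e$ be a common margin of the $Q_i$. Prepare all $h_i$ and $\phi_j$ by
Lemma~\ref{lem:units}, with $2|\log(1-\eta)|<\e/2$. It suffices to integrate
over one cell, which we may take in the form
$$
 x\in X,\qquad y=\theta(x)\pm z,\qquad a(x)<z<b(x).
$$
After further cutting, the coefficients of all monomials have constant sign
on $X$, and one of the following two cases holds throughout $X$.

\emph{Case 1: $0<a<b<\infty$.} Put $z=be^{-u}$ and $L=\log(b/a)$, so that
$0<u<L$. If a monomial $\chi=c(x)z^p$ takes values in $(0,1]$ on the cell,
then
\begin{equation}\label{eq:mono}
 -\log\chi=\begin{cases}-\log(cb^p)+pu,&p\ge0,\\
 -\log(ca^p)+|p|(L-u),&p<0.\end{cases}
\end{equation}
By continuity in $z$, the first summand is nonnegative. This applies to the
nonzero $|\psi_j|$. Moreover $\phi_j=\chi_jU_j/(1-\eta)$ for a monomial
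$\chi_j$ with values in $(0,1]$. Thus $-\log\phi_j$ differs from
$-\log\chi_j$ by a holomorphic function of $\psi$ of modulus less than
$\e/2$. Finally,
$$
 z^r|dz|=b^{r+1}e^{-(r+1)u}du=a^{r+1}e^{(r+1)(L-u)}du,
$$
and one of these two exponentials belongs to $\J$ as a function of
$(u,L-u)$. By Lemma~\ref{lem:closure}(a),(b), the integral over the fibre is
a sum of terms
$$
 \wt h(x)\int_0^{L(x)}\wt Q\bigl(w(x),u,L(x)-u\bigr)\,du,\qquad \wt Q\in\J.
$$
Here $\wt h$ is definable, and $L$ and the components of $w$ have the form
$-\log\phi$ with $\phi\colon X\to(0,1]$ definable. By
Lemma~\ref{lem:closure}(c) these terms, extended by zero outside $X$, lie in
$\cC_m$.

\emph{Case 2: $0=a<b<\infty$ or $0<a<b=\infty$.} Put $z=be^{-u}$ or $z=ae^u$
respectively, so that $0<u<\infty$. A monomial with values in $(0,1]$ now
equals $\phi(x)e^{-|p|u}$ with $0<\phi\le1$. As before, the integrand
becomes a sum of terms $\wt h(x)e^{ru}\wt Q(w(x),u)$. Apply
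Lemma~\ref{lem:exp} with $A$ larger than all the numbers $r$. The remainders
are integrable, and their integrals lie in $\cC_m$ by
Lemma~\ref{lem:closure}(d). What is left is a finite sum
$\sum c_{\beta j}(x)u^je^{-\beta u}$ over distinct pairs $(\beta,j)$, with
$c_{\beta j}\in\cC_m$. If $f(x,\cdot)$ is integrable, then
$c_{\beta j}(x)=0$ for $\beta\le0$, and this sum has the integral
$\sum_{\beta>0}c_{\beta j}(x)\,j!\,\beta^{-j-1}$. \qed

\section{Hardy fields on half-planes and quasianalyticity}\label{sec:H}

\subsection{Good coordinates}
By a Hardy field we mean a field $H\supset\R$ of germs at $+\infty$ of real
analytic functions, closed under differentiation. We write $a\ll b$ if
$a/b\to0$. Any $x\in H$ tending to $+\infty$ can serve as the independent
variable, and $H$ is closed under $d/dx$. A \emph{half-plane} is a set
$\{\Re x>R\}$, and \emph{uniformly} means uniformly in $\Im x$ as
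$\Re x\to+\infty$.

\begin{Def}
The element $x$ is a \emph{good coordinate} for $H$ if every $m\in H$, as a
function of $x$, extends holomorphically to a half-plane, and tends to $0$
uniformly whenever it tends to $0$ on the real axis.
\end{Def}

\begin{Lem}\label{lem:good}
Let $x$ be a good coordinate for $H$.
\begin{enumerate}
\item[(a)] If $p$ is a real germ with $p'\in H$, $p\to+\infty$ and $p\ll x$,
then $\Re p\to+\infty$ uniformly.
\item[(b)] Every positive $X\in H$ with $X\gg x$ is a good coordinate.
\end{enumerate}
\end{Lem}

\begin{proof}
We first show the following.
\begin{quote}
$(*)$ If $q\in H$, $q\to0$ and $q>x^{-3/2}$, then $\Im q\le0$ on the upper
half of some half-plane.
\end{quote}
Put $\eta=-xq'/q\in H$. Since $\int^\infty\eta\,dx/x=+\infty$, the germ
$\eta$ is positive, and its limit lies in $[0,3/2]$. The limit of
$x\eta'/\eta\in H$ is zero: a positive limit would make $\eta$ unbounded,
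and a negative one would make the integral converge. Both limits are
uniform. Integrate along the circular arc $x=re^{i\varphi}$, starting from
the real axis. Then $\arg\eta=\int\Re(x\eta'/\eta)\,d\varphi$ is small, so
$0<\Re\eta<2$ on a half-plane. Hence $\arg q=-\int\Re\eta\,d\varphi$ lies in
$(-\pi,0]$ on its upper half. This proves $(*)$.

(a) The germ $q=p'$ is positive, tends to $0$ and is not integrable, so
$(*)$ applies. For $s\ge0$ we get $\partial_s\Re p(x+is)=-\Im q\ge0$. By
symmetry, $\Re p(x)\ge p(\Re x)$ on a half-plane.

(b) It suffices to extend the inverse function $x=\phi(X)$ to a half-plane
so that $\Re\phi\to+\infty$ uniformly. The germ $\theta=X/(xX')\in H$ has a
limit in $[0,1]$.

If this limit is at least $1/2$, then $X\le x^{2+o(1)}$, and $(*)$ applies
to $q=1/X'=\theta x/X$. Continue $\phi$ upwards from the real axis by
solving $dx/ds=iq(x)$, where $s=\Im X$. The solution stays in $\Im x\ge0$,
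because $q>0$ on the real axis. By $(*)$ its real part does not decrease.
Since $q$ is bounded, it exists for all $s\ge0$. By symmetry $\phi$ extends
to a half-plane, and $\Re\phi(X)\ge\phi(\Re X)$.

Otherwise $|\theta|<1/2$ on a half-plane. Continue $\phi$ along the arcs
$|X|=\mathrm{const}$, $|\arg X|<\pi/2$, by solving
$d\log x/d\log X=\theta(x)$. Then $|\log\phi(X)-\log\phi(|X|)|<\pi/4$, so
$\Re\phi(X)\ge\phi(|X|)/4$. For large $|X|$ the solution therefore stays in
that half-plane.
\end{proof}

\subsection{Adjoining an exponential}
Let $H$ be a real closed Hardy field. Suppose that $v,\ell\in H$ are
positive and
\begin{equation}\label{eq:vl}
 \begin{gathered}
 1\ll\ell\ll v,\qquad \log|m|\ll\ell\ \text{ for all }m\in H^\times,\\
 X=v-\ell\ \text{ is a good coordinate for }H.
 \end{gathered}
\end{equation}
Put $t=e^{-v}$; half-planes now refer to $X$. Let $H\langle t\rangle$ be the
set of real germs $f$ which extend holomorphically to a half-plane and have
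the following property. For every $A$ there is a finite sum
$\sum m_\alpha t^\alpha$, with $m_\alpha\in H$ and $\alpha\in\R$, which
differs from $f$ by $O(|t|^A)$ on some half-plane.

\begin{Lem}\label{lem:Ht}
\begin{enumerate}
\item[(a)] $mt^\beta\to0$ uniformly, for all $m\in H$ and $\beta>0$.
\item[(b)] If for every $A$ we have $f=O(|t|^A)$ on some half-plane, where
$f\in H\langle t\rangle$, then $f=0$.
\item[(c)] $H\langle t\rangle$ is a real closed Hardy field, and $X$ is a
good coordinate for it.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) For $m>0$ we have
$\log|mt^\beta|=-\beta\Re X-\Re(\beta\ell-\log m)$. Apply
Lemma~\ref{lem:good}(a) to $p=\beta\ell-\log m$.

(b) On some closed half-plane $\Re X\ge R$ the function $f$ is bounded by a
constant $C$, and $|t|\le e^{-\Re X}$. For every $A>0$ the function
$fe^{AX}$ is bounded there. By the Phragm\'en--Lindel\"of principle,
$|f|\le Ce^{-A(\Re X-R)}$. Let $A\to\infty$.

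(c) By (a), $H\langle t\rangle$ is a ring. It contains every real
holomorphic germ which can be approximated by its elements up to $O(|t|^A)$,
on half-planes, for all $A$. By (a) and (b), a nonzero element is
$mt^\alpha(1+O(|t|^\beta))$ with $m\in H^\times$ and $\beta>0$. We call
$\alpha$ its \emph{order}. The geometric series gives the inverse. Since
$dv/dX\to1$ uniformly, Cauchy's estimates on unit discs give closure under
$d/dX$. An element tending to $0$ on the real axis has either $\alpha>0$, or
$\alpha=0$ and $m\to0$. So $X$ is a good coordinate.

The order is a valuation with value group $\R$ and real closed residue field
$H$. It remains to check that it is henselian, that is, that
$1+z+a_2z^2+\dots+a_nz^n$ has a root of order $0$ when all $a_i$ have
positive order. On a half-plane the map $z\mapsto-1-\sum a_iz^i$ is a
contraction of the disc $|z|\le2$, with ratio $O(|t|^\beta)$ for some
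$\beta>0$. The iterates of $-1$ lie in $H\langle t\rangle$, and the $\nu$-th
one differs from the fixed point by $O(|t|^{\beta\nu})$. So the fixed point
lies in $H\langle t\rangle$.
\end{proof}

\section{Analytic families and Weierstrass division}\label{sec:W}

\subsection{Bases}
Fix a nonprincipal ultrapower $\R^*$ of $\R$ over $\N$. Real sets and
functions are extended to $\R^*$ without change of notation. In $\R^*$,
$a\ll b$ means that $a/b$ is infinitesimal.

\begin{Def}
A \emph{base} consists of
\begin{itemize}
\item a filter basis $\cF$ of connected open subsets of some $\R^p$, called
\emph{domains};
\item a \emph{marked point} $\sigma^*\in(\R^*)^p$, lying in every domain;
\item a real closed field $M\supset\R$ of germs along $\cF$ of real analytic
functions;
\item a set of \emph{arcs} $\gamma$, which are germs at $+\infty$ of
analytic curves in $\R^p$, each equipped with a real closed Hardy field
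$H_\gamma$.
\end{itemize}
For a domain $D$, let $\cA(D)$ be the ring of analytic functions $m$ on $D$
whose germ lies in $M$ and for which $m\circ\gamma\in H_\gamma$ for every
arc $\gamma$ in $D$. We require:
\begin{enumerate}
\item[(B1)] an analytic function on a domain $D$ which vanishes along all
arcs in $D$ is zero;
\item[(B2)] every element of $M$ has a representative in some $\cA(D)$.
\end{enumerate}
\end{Def}

Evaluation at $\sigma^*$ embeds $M$ in $\R^*$. A strict inequality between
elements of $M$ which holds at $\sigma^*$ holds on some domain, because
positive elements are squares of invertible ones. An element of $\cA(D)$
with zero germ vanishes on all of $D$. We may always \emph{restrict} a base
to a domain, keeping only the domains and arcs contained in it.

We call the base \emph{scaled} by $v_-,v\in M$ if $B=ve^{v_-}$ belongs to
$M$ and the following conditions hold.
\begin{enumerate}
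\item[(S1)] At $\sigma^*$ we have $v>0$ and $1\le v_-\ll v$, and every
element of $M$ is bounded by a power of $B$.
\item[(S2)] On every arc, $v_-,v,B\in H_\gamma$, $v>0$ and $1\le v_-\ll v$.
Every element of $H_\gamma$ is bounded by a power of $B$, and every positive
$X\in H_\gamma$ with $X\gg v_-$ is a good coordinate.
\end{enumerate}
Then \eqref{eq:vl} holds on each arc with $\ell=\sqrt{vv_-}$. Put
$t=e^{-v}$ and $H'_\gamma=H_\gamma\langle t\rangle$. Let $\cO$ be the ring
of elements of $\R^*$ bounded by a power of $B(\sigma^*)$, and $\fo$ its
maximal ideal.

\subsection{The rings $W_n$}
Fix a scaled base. A \emph{complexification} $\wt D$ of a domain $D$ is the
disjoint union of a connected complex neighbourhood of $D$ and of one
half-plane in the coordinate $v-\ell$ for each arc in $D$. A \emph{function
on} $\wt D$ is holomorphic, is real on $D$, and on each half-plane continues
its own restriction to the corresponding arc. To \emph{shrink} $\wt D$ is to
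pass to a smaller domain, neighbourhood and half-planes. Each half-plane is
shrunk separately; no uniformity in $\gamma$ is required of them.

We always assume $|B|\ge2$ and $|t|\le1$ on $\wt D$. Given $m\in M$, and
given $L,\beta>0$, after shrinking we have on all of $\wt D$
\begin{equation}\label{eq:shrink}
 |m|\le|B|^N\ \text{ for some }N,\qquad |B|^L|t|^\beta\le1 .
\end{equation}
Near $D$ this follows from (S1). On the half-planes the first inequality
holds because $|m|<B^{N-1}$ on $D$ implies $m/B^N\to0$ on every arc in $D$.
The second one follows from Lemma~\ref{lem:Ht}(a).

Consider power series $f=\sum c_\mu\xi^\mu$ in $\xi=(\xi_1,\dots,\xi_n)$
whose coefficients are functions on $\wt D$. For radii $\rho_i=|B|^{-N_i}$
put $\|f\|=\sum|c_\mu|\rho^\mu$. This is a submultiplicative norm at each
point of $\wt D$.

\begin{Def}\label{def:W}
The series $f$ belongs to $W_n$ if there are $\wt D$, radii $\rho$, a
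discrete set $\Lambda$ and series $f_\alpha$, $\alpha\in\Lambda$, on $\wt D$
with coefficients in $\cA(D)$, such that on $\wt D$
$$
 \|f_\alpha\|\le|B|^{N(\alpha)},\qquad
 \Bigl\|f-\sum_{\alpha<A}t^\alpha f_\alpha\Bigr\|\le|B|^{N(A)}|t|^A
 \quad\text{for all }A\ge0 .
$$
Series which agree after shrinking are identified.
\end{Def}

It is essential that $\wt D$ and $\rho$ do not depend on $\alpha$ and $A$.
Clearly $W_n$ is a ring containing $M$ and the $t^\alpha$, $\alpha\ge0$, and
it is stable under real linear changes of $\xi$. The germs of the $f_\alpha$
are determined by $f$, and we call $f_0(0)\in M$ the \emph{constant term}. A
monic polynomial in $W_{n-1}[\xi_n]$ is \emph{distinguished} if its other
coefficients have zero constant terms.

Each $f\in W_n$ is a real analytic function on a \emph{tube}
$$
 \Omega(D,L)=\{(\sigma,\xi):\sigma\in D,\ |\xi|<B(\sigma)^{-L}\}.
$$
On a small tube $f$ and its first derivatives in $\xi$ are bounded by a
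power of $B$. So for $\xi^*\in\fo^n$ the value
$f(\xi^*):=f(\sigma^*,\xi^*)$ lies in $\cO$, and it is Lipschitz in $\xi^*$
with a constant from $\cO$. If the constant term is zero, then $|f|$ is less
than any prescribed power of $B$ on a small enough tube. The same is
therefore true of the roots of a distinguished polynomial.

We also need the \emph{trivial base}: $p=0$, $M=\R$, and one constant arc.
For it we put $B=2$ and $W_n=\R\{\xi\}$, and we omit all factors $t^\alpha$.
As $H'_\gamma$ we take the field of convergent real Puiseux series in $1/x$,
with its usual order. This is a real closed Hardy field in which every
element tending to $+\infty$ is a good coordinate. The next three lemmas
hold for a scaled or trivial base.

\begin{Lem}\label{lem:W}
\begin{enumerate}
\item[(a)] A nonzero element of $W_0$ is $t^\alpha$ times a unit. If
$n\ge1$ and $0\ne f\in W_n$, then after a real linear change of $\xi$ we
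have $f=t^\alpha UP$, where $U$ is a unit and $P$ is distinguished. Every
$g\in W_n$ equals $qP+r$ with $q\in W_n$ and $r\in W_{n-1}[\xi_n]$.
\item[(b)] Let $f$ and $D$ be as in Definition~\ref{def:W}, let $\gamma$ be
an arc in $D$, and let $\zeta_1,\dots,\zeta_n\in H'_\gamma$ have positive
order. Then $f(\gamma,\zeta)\in H'_\gamma$. Its order is positive if the
constant term of $f$ is zero.
\end{enumerate}
\end{Lem}

\begin{proof}
For the trivial base this is classical. Let the base be scaled.

(b) On a half-plane $|\zeta_i|\le\rho_i|t|^\beta$ for some $\beta>0$.
Discard the terms with $\alpha\ge A$ or $|\mu|\ge A/\beta$. What remains is
a finite sum, which lies in $H'_\gamma$. The error is at most $|B|^N|t|^A$,
which is $O(|t|^{A-1})$. Both assertions follow.

(a) If the coefficients of $f_\alpha$ have zero germs, then $f_\alpha$
vanishes on all of $\wt D$. Suppose that this happens for every $\alpha$.
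Then each coefficient of $f$ vanishes on every arc in $D$, by
Lemma~\ref{lem:Ht}(a),(b), and $f=0$ by (B1). So there is a least $\alpha$
with $f_\alpha\ne0$, and $t^{-\alpha}f\in W_n$. We may thus assume
$f_0\ne0$. After a real linear change and division by an element of $M$,
$$
 f_0(0,\dots,0,\xi_n)=\xi_n^d+O(\xi_n^{d+1}).
$$

We now follow the usual Banach algebra proof of Weierstrass division. Write
$f=\xi_n^d-h_0-h_1$ with $h_0=\xi_n^d-f_0$. Decreasing first $\rho_n$ and
then the other radii, we get $\|h_0\|\le\rho_n^d/4$. We have
$\|h_1\|\le|B|^N|t|^\beta$ for some $\beta>0$, so by \eqref{eq:shrink} we
may also assume $\|h_1\|\le\rho_n^d/4$. Let $\cS g$ be the quotient of $g$
on division by $\xi_n^d$, and put
$$
 \cT=\sum_{j\ge0}(\cS h_0)^j\cS,\qquad q=\sum_{j\ge0}(\cT h_1)^j\cT g ,
$$
where $h_0,h_1$ act by multiplication. Then $\|\cT\|\le\frac43\rho_n^{-d}$
and $\|\cT h_1\|\le\frac13$, so both series converge. Since
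$q=\cS(g+h_0q+h_1q)$, the difference $r=g-qf$ is a polynomial in $\xi_n$ of
degree less than $d$.

Give $\xi_n$ weight $1$ and the other variables weight $d+1$. Then $\cS h_0$
raises weights. Hence $\cT$ preserves the set of series with coefficients in
$\cA(D)$. Moreover $\|\cT h_1\|\le|B|^{N'}|t|^\beta$. So up to an error
$|B|^{N''}|t|^A$ only finitely many terms of the series for $q$ matter.
Inserting the expansions of $h_1$ and $g$ into them shows that $q\in W_n$,
with no further shrinking. Thus $r\in W_{n-1}[\xi_n]$.

The case $d=0$, which also makes sense for $n=0$, shows that elements with
nonzero constant term are units. In general take $g=\xi_n^d$ and
$P=\xi_n^d-r=qf$. Setting $\xi_1=\dots=\xi_{n-1}=0$ in $P_0=q_0f_0$, we see
that $P$ is distinguished and that $q$ has constant term $1$.
\end{proof}

\subsection{Extension of a base}

\begin{Lem}\label{lem:generic}
Let $\xi^*\in\fo^n$ satisfy $f(\xi^*)\ne0$ for all nonzero $f\in W_n$. Then
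there is a base in $\R^{p+n}$ with marked point $(\sigma^*,\xi^*)$, whose
field is a real closure of the fraction field of $W_n$, and such that every
tube contains a domain. Its arcs are the pairs $(\gamma,\zeta)$ with
$\zeta_i\in H'_\gamma$ of positive order, equipped with the fields
$H'_\gamma$.
\end{Lem}

\begin{proof}
Call a connected open set \emph{rich} if it contains the new marked point
and satisfies (B1) for the new arcs. We claim that $\Omega\cap\{f\ne0\}$
contains a rich set, for every nonzero $f\in W_n$ and every tube $\Omega$ on
which $f$ is defined.

We use induction on $n$. For $n=0$ the claim follows from
Lemma~\ref{lem:W}(a) and (B1). For $n\ge1$ we may assume, after a linear
change and shrinking $\Omega=\Omega(D,L)$, that $f=P$ is distinguished. Let
$\Delta\in W_{n-1}$ be the first nonzero principal subresultant coefficient
of $P$ and $\partial P/\partial\xi_n$, with $\Delta=1$ if $P=1$. On a small
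tube the number of distinct complex roots of $P$ is constant where
$\Delta\ne0$. By induction this locus contains a rich set $E'$. We take the
tube so small that $(\xi_1,\dots,\xi_{n-1})$ and all roots of $P$ have
modulus less than $B^{-L-1}$ on $E'$.

Over $E'$ the real roots of $P$ are analytic functions
$\theta_1<\dots<\theta_s$. Put $\theta_0=-B^{-L-1}$ and
$\theta_{s+1}=B^{-L-1}$. The marked point lies in one of the bands
$E=\{\theta_i<\xi_n<\theta_{i+1}\}$ over $E'$. This band is connected, open
and contained in $\Omega\cap\{P\ne0\}$.

Let $h$ be analytic on $E$ and vanish along all arcs in $E$. Take an arc
$\gamma'=(\gamma,\zeta')$ in $E'$. By Lemma~\ref{lem:W}(b) and real
closedness, the restrictions of $\theta_1,\dots,\theta_s$ to $\gamma'$ lie
in $H'_\gamma$ and have positive order (the order of $0$ is $+\infty$).
Those of $\theta_0$ and $\theta_{s+1}$ have order zero. So there are
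elements $\omega_0<\omega_1$ of $H'_\gamma$, of positive order, strictly
between $\theta_i$ and $\theta_{i+1}$. For $0\le c\le1$ the arc
$(\gamma',(1-c)\omega_0+c\,\omega_1)$ lies in $E$, and $h$ vanishes along
it. By analyticity $h$ vanishes on the whole fibres of $E$ over $\gamma'$.
Hence the analytic functions
$\partial_{\xi_n}^jh\bigl(\cdot,(\theta_i+\theta_{i+1})/2\bigr)$, $j\ge0$,
vanish along every arc in $E'$. As $E'$ is rich, they are zero, and so
$h=0$. This proves the claim.

As new domains take those connected components of the sets
$\Omega\cap\{f\ne0\}$ which contain the marked point. By the claim they
exist and are rich. They form a filter basis, since $W_n$ has no zero
divisors by hypothesis. The analytic germs along this filter form an
integral domain containing the fraction field of $W_n$. Let $M'$ be the
field of all germs algebraic over that fraction field.

Take a monic irreducible polynomial over the fraction field. On a domain
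where its coefficients are defined and its discriminant has no zeros, its
real roots are analytic. Each of its roots in $\R^*$ is the value of one of
them at the marked point. So evaluation maps $M'$ onto the real closure of
the fraction field in $\R^*$. Finally, (B2) follows from
Lemma~\ref{lem:W}(b) and the real closedness of $H'_\gamma$.
\end{proof}

An arbitrary point reduces to this situation after a small correction.

\begin{Lem}\label{lem:lift}
Let $\cO'\supset\cO$ be a convex subring of $\R^*$ with maximal ideal
$\fo'$. If the base is scaled, assume that $1/t(\sigma^*)\in\cO'$. Let
$\xi^*\in\fo^n$. Then Lemma~\ref{lem:generic}, applied to a suitable tuple
of length at most $n$, gives a base whose field $M'$ has values in $\cO'$
and contains a tuple $\wt\xi$ such that:
\begin{enumerate}
\item[(a)] the value of $\wt\xi$ is congruent to $\xi^*$ modulo $\fo'$;
\item[(b)] $f(\wt\xi)\in M'$ for all $f\in W_n$;
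\item[(c)] on all arcs in some domain, the components of $\wt\xi$ are
elements of $H'_\gamma$ of positive order.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose first that $f(\xi^*)\notin\fo'$ for all nonzero $f\in W_n$. By
Lemma~\ref{lem:W}(a) this is always so for $n=0$. Apply
Lemma~\ref{lem:generic} to $\xi^*$ and take $\wt\xi=\xi$. The fraction field
of $W_n$ has values in $\cO'$. So does $M'$, because $\cO'$ is integrally
closed.

Otherwise, after a linear change, $P(\xi^*)\in\fo'$ for some distinguished
polynomial $P$. By induction on $n$ we obtain a base with field $M'$, and
$\wt\xi{}'=(\wt\xi_1,\dots,\wt\xi_{n-1})$, for the first $n-1$ components of
$\xi^*$. The polynomial $P(\wt\xi{}',\cdot)$ has coefficients in $M'$. By
the Lipschitz property its value at $\xi_n^*$ lies in $\fo'$. Factor it over
$M'$. Nonzero elements of $M'$ are units of $\cO'$, so a factor
$(\xi_n^*-a)^2+b^2$ with $b\ne0$ is not in $\fo'$. Hence some root
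$\wt\xi_n\in M'$ is congruent to $\xi_n^*$. This gives (a).

In particular the value of $\wt\xi$ lies in $\fo^n$, so for each $L$ we have
$|\wt\xi|<B^{-L}$ on some domain. We may therefore substitute $\wt\xi$ into
$f=qP+r$ and get $f(\wt\xi)=r(\wt\xi)\in M'$. This is (b). Finally,
$\wt\xi_n$ is a root of a distinguished polynomial, so (c) follows from
Lemma~\ref{lem:W}(b).
\end{proof}

\section{Finiteness of solutions and proof of Theorem~\ref{thm:main}}

\subsection{The scales of a solution}
Suppose that the system $F=0$ of Theorem~\ref{thm:finite} has a sequence of
distinct nondegenerate solutions. It defines a nondegenerate solution
$a\in(\R^*)^n$, with nonnegative coordinates, which is not real.

If some coordinate of $a$ is infinite, take the largest one and subtract
real multiples of it from the others, so that they become negligible
compared with it. Repeat this with the absolute values of the remainders. We
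obtain
\begin{equation}\label{eq:flag}
 a=Gv+b+y,\qquad 1=v_0\ll v_1\ll\dots\ll v_k ,
\end{equation}
where $v=(v_1,\dots,v_k)$ has positive entries, $k\ge0$, $G$ and $b$ are
real, and $y$ is infinitesimal. Regard $b$ as column $0$ of $G$. The last
nonzero entry of each row is positive. Replace each $v_j$, $j\ge1$, by
$v_j-Cv_{j-1}$. Then $G_{il}$ becomes $\sum_{j\ge l}G_{ij}C^{j-l}$. So for a
large real $C$ all entries of $G$ and $b$ are nonnegative.

Append to $y$ the infinitesimals $\delta_j=v_{j-1}/v_j$, $1\le j\le k$, as
extra coordinates which do not enter \eqref{eq:flag}. By
Lemma~\ref{lem:closure}(a), the $F_i$ and their Jacobian determinant become
functions of class $\J$ in the variables $(y,v)$. Fix $\e>0$ smaller than
their margins. Let $\fR_j$ be the ring of functions of class $\J$ in
$(y,v_1,\dots,v_j)$ which have some margin greater than $\e$. It is closed
under differentiation. By Lemma~\ref{lem:exp}, the expansion of an element
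of $\fR_j$ in powers of $e^{-v_j}$ has coefficients in $\fR_{j-1}[v_j]$.

For $1\le j\le k$ let $\cO_j$ be the ring of elements of $\R^*$ bounded by a
power of $v_je^{v_{j-1}}$. Put $\cO_{k+1}=\R^*$. These rings increase, and
$e^{v_j}\in\cO_{j+1}$. Let $\fo_j$ be their maximal ideals, so that
$\fo_{k+1}=0$.

\subsection{Proof of Theorem~\ref{thm:finite}}

\begin{Lem}\label{lem:ind}
For each $j=0,\dots,k$ there are a base whose field $M$ has values in
$\cO_{j+1}$, a domain $D$, and a tuple
$\wt c=(\wt y,\wt v_1,\dots,\wt v_j)$ of elements of $M$, such that:
\begin{enumerate}
\item[(i)] the value of $\wt c$ is congruent to $(y,v_1,\dots,v_j)$ modulo
$\fo_{j+1}$;
\item[(ii)] $Q(\wt c)\in\cA(D)$ for all $Q\in\fR_j$;
\item[(iii)] on every arc in $D$ we have $\wt y\to0$, $\wt v_i>0$ and
$1=\wt v_0\ll\dots\ll\wt v_j$, and every positive $X\in H_\gamma$ with
$X\gg\wt v_j$ is a good coordinate;
\item[(iv)] $H_\gamma$ is the Puiseux field if $j=0$; if $j>0$, its elements
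are bounded by powers of $e^{\wt v_j}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $j=0$ apply Lemma~\ref{lem:lift} to the trivial base, with $\xi^*=y$ and
$\cO'=\cO_1$. The elements of $\fR_0$ are power series converging on one
polydisc, so one domain serves for all of them.

Assume the statement for $j-1$. Put $\wt v_j=\wt v_{j-1}/\wt\delta_j$, where
$\wt\delta_j$ is the corresponding component of $\wt y$. Since $\delta_j$ is
a unit of $\cO_j$, the value of $\wt v_j$ is congruent to $v_j$ modulo
$\fo_j$. Restrict the base to a domain inside $D$ on which $\wt\delta_j>0$.
By (i)--(iv) it is now scaled by $v_-=\wt v_{j-1}$ and $v=\wt v_j$, with
$\cO=\cO_j$. Note that $e^{-\wt v_i}$ lies in $\cA(D)$ for $i<j$, by (ii).

Write $c=(\wt y,\wt v_1,\dots,\wt v_j)$. We claim that $Q(c+\xi)$ satisfies
Definition~\ref{def:W} for every $Q\in\fR_j$, with $\wt D$ and $\rho$
independent of $Q$. Choose $\wt D$ on which $|\wt y_i|<\e/2$,
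$\Re\wt v_i>0$, and $|c|$ is bounded by a power of $|B|$. This is possible
on the half-planes, since $\wt y$, $t$ and the $e^{-\wt v_i}$ with
$1\le i<j$ tend to zero uniformly. Let $\xi_\bullet$ be the last component
of $\xi$. Then \eqref{eq:exp} gives
$$
 Q(c+\xi)=\sum_{\alpha<A}t^\alpha e^{-\alpha\xi_\bullet}Q_\alpha(c+\xi)
 +t^Ae^{-A\xi_\bullet}R_A(c+\xi).
$$
The factors of $t^\alpha$ and $t^A$ are holomorphic and bounded by powers of
$|B|$ for $|\xi_i|\le\e/2$. So Cauchy's estimates give the required bounds,
for any radii $\rho_i\le\e/4$. The Taylor coefficients of the factor of
$t^\alpha$ are values at $c$ of elements of $\fR_{j-1}[v_j]$. They lie in
$\cA(D)$ by (ii). This proves the claim.

Apply Lemma~\ref{lem:lift} with $\cO'=\cO_{j+1}$ and
$\xi^*=(y,v_1,\dots,v_j)-c(\sigma^*)$, and put $\wt c=c+\wt\xi$. Then (i)
holds. Take a new domain which lies over the domain of $\wt D$, and on which
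$|\wt\xi_i|<\rho_i$ and Lemma~\ref{lem:lift}(c) hold. Then (ii) follows from
the claim, Lemma~\ref{lem:lift}(b) and Lemma~\ref{lem:W}(b). On arcs
$\wt\xi\to0$, and $H'_\gamma$ has the good coordinate $v-\ell$, which is
asymptotic to the new $\wt v_j$. So (iii) follows from
Lemma~\ref{lem:good}(b). Finally, every element of $H'_\gamma$ is bounded by
a power of $1/t$, which gives (iv).
\end{proof}

Take $j=k$ and put $\wt a=G\wt v+b+\wt y$. Since $\fo_{k+1}=0$, the value of
$\wt a$ at the marked point is exactly $a$. By (ii), the germs $F_i(\wt a)$
and $\det F'(\wt a)$ lie in the field $M$. At the marked point the former
vanish and the latter does not. Hence on some domain $\wt a$ is a continuous
map into the set of nondegenerate real zeros of $F$. This set is discrete
and the domain is connected, so $\wt a$ is constant. Then $a$ is real, a
contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
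We use Lion's theorem \cite{Li}.

\begin{quote}\itshape
Let $\mathfrak F_n$, $n\ge1$, be algebras of real analytic functions on
$\R^n$ containing the affine functions. Assume that they are stable under
partial derivatives, right composition with affine maps, and inversion of
nowhere vanishing elements. If every map in $(\mathfrak F_n)^n$, for every
$n$, has finitely many nondegenerate zeros, then these functions generate an
o-minimal expansion of the real field.
\end{quote}

Consider the functions $E(x,\ell_1(x)^2,\dots,\ell_m(x)^2)$ on $\R^n$, where
$E(x,w)$ is a polynomial in $x$ with coefficients in $\J_m$ and the $\ell_i$
are affine. Let $\mathfrak F_n$ consist of the quotients of such functions
with nowhere vanishing denominators. The stability conditions are clear. The
nondegenerate zeros of a square system are those of its numerators. They
correspond to the nondegenerate solutions of a system
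$$
 E_1(x,w)=\dots=E_n(x,w)=0,\qquad w_i=\ell_i(x)^2,\quad i=1,\dots,m .
$$
In each orthant of the variables $x$ this is, after changes of sign, a
system as in Theorem~\ref{thm:finite}. So Lion's theorem applies. Denote the
resulting o-minimal structure by $\R_\J$.

This structure defines every $Q\in\J_m$ on $[0,\infty)^m$. In particular it
defines $e^{-w}$, and $h(e^{-w})$ for every real $h$ holomorphic near the
closed unit polydisc. By rescaling and compactness it defines all restricted
analytic functions. So it expands $\Ranexp$ and defines all elements of the
algebras $\cC_m$.

Let $f$ be power-subanalytic. By Theorem~\ref{thm:stable} the function
$$
 (x,R)\longmapsto\int_{|y|<R}\min(|f(x,y)|,R)\,dy,\qquad R>0,
$$
is definable in $\R_\J$. The function $f(x,\cdot)$ is integrable exactly
when this integral is bounded in $R$, which is a definable condition on $x$.
Where it holds, $I_f$ coincides with an element of $\cC_m$, again by
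Theorem~\ref{thm:stable}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:vol}]
Decompose $Y$ into power-subanalytic $C^1$ cells. The nonempty fibres of a
cell have one dimension. They have measure $0$ if it is less than $k$, and
measure $+\infty$ if it is greater than $k$. If it equals $k$, they are
$C^1$ graphs over open subsets of a fixed coordinate $k$-plane. Their area
element is power-subanalytic, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
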